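\documentclass[11pt,fleqn]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\veps}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ta}{{\tilde\alpha}}
\newcommand{\ee}{{\mathrm e}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{^{\top}}
\newcommand{\op}{{\mathrm{op}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\err}{err}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\def\compactify{\itemsep=0pt \topsep=0pt \partopsep=0pt \parsep=0pt}

\title{Optimal Dimension Reduction for Snowflakes of Doubling Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gottlieb and Krauthgamer showed that once Euclidean distances are raised to a power $\alpha<1$, a set can be embedded with distortion $1+\veps$ in a dimension governed by its doubling dimension $d$ rather than by its size. For fixed $\alpha$ the best bound so far, due to Bartal, Recht and Schulman, is $\tilde O(\veps^{-3}d)$. We prove the exact analogue of the Johnson--Lindenstrauss bound:
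\begin{quote}
{\em The $\alpha$-snowflake of every subset of $\ell_2$ of doubling dimension $d$ embeds with distortion $1+\veps$ into $\ell_2^k$, for $k=O(\veps^{-2}d/\min\{\alpha,1-\alpha\})$.}
\end{quote}
This answers a question of Naor and Ren, and for fixed $\alpha$ it is optimal whenever $d=\Omega(\log\frac1\veps)$. We also treat the remaining range: for fixed $\alpha$ and all $d$ and $\veps$, the optimal target dimension is $\Theta(d)\cdot\veps^{-2+\Theta(1/d)}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

How many coordinates are needed to represent the distances in a Euclidean point set? In terms of the number of points, the answer is given by the JL-Lemma.

\begin{theorem}[Johnson and Lindenstrauss \cite{JL84}]
For $0<\veps<1$, any $n$ points of $\ell_2$ embed with distortion $1+\veps$ into $\ell_2^k$, where $k=O(\veps^{-2}\log n)$.
\end{theorem}

Here a map has \emph{distortion} $1+\veps$ if, after rescaling, it multiplies every distance by a factor in $[1,1+\veps]$. The bound is tight for $\veps\ge n^{-0.49}$ \cite{LN17,AK17}. One would like to replace $\log n$ by a measure of intrinsic dimension. The standard choice is the \emph{doubling dimension} $\dim S=\log_2\lambda$, where $\lambda$ is the least number such that each ball of $S$ is covered by $\lambda$ balls of $S$ of half the radius. The possibility of such a replacement was raised in \cite{LP01,GKL03}, and was recently ruled out, even with arbitrary finite distortion \cite{Ope26}.

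The situation is different for the \emph{$\alpha$-snowflake} of $S$, that is, the metric $\|x-y\|^\alpha$ with $0<\alpha<1$. Write $\ta=\min\{\alpha,1-\alpha\}$, and let $k_\alpha(d,\veps)$ be the least $k$ such that the $\alpha$-snowflake of every finite $S\subset\ell_2$ with $\dim S\le d$ embeds into $\ell_2^k$ with distortion $1+\veps$. Gottlieb and Krauthgamer \cite{GK15} proved that $k_\alpha(d,\veps)=\tilde O(\veps^{-4}\ta^{-2}d^2)$, where $\tilde O$ hides logarithmic factors. Bartal, Recht and Schulman \cite{BRS11} improved this to $\tilde O(\veps^{-3}\ta^{-2}d)$, which is $O(d\log d)$ for fixed $\veps$ and $\alpha$.

\begin{question}\label{q}
Is $k_\alpha(d,\veps)=O(\veps^{-2}d)$ for every fixed $0<\alpha<1$?
\end{question}

Already the weaker form of this question, with constant distortion and dimension $O(d)$, is stated as open by Naor and Ren \cite{NR26}, who call it the sharp Lang--Plaut problem for snowflakes.

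\subsection{Results and Techniques}

\paragraph{Snowflake embedding.}
Our main result, proved in Section \ref{sec:l2}, answers Question \ref{q} positively. Its implied constant is absolute.

\begin{theorem}\label{thm:main}
Let $0<\veps<1/4$ and $0<\alpha<1$. For every finite $S\subset\ell_2$ there is a map $\Phi:S\to\ell_2^k$ with $k=O(\veps^{-2}\ta^{-1}\dim S)$ such that
\[
 \|x-y\|^\alpha\le\|\Phi(x)-\Phi(y)\|\le(1+\veps)\|x-y\|^\alpha,\qquad\forall x,y\in S.
\]
\end{theorem}

The theorem extends to infinite sets by compactness.

\paragraph{The whole range of $d$ and $\veps$.}
When $d$ is much smaller than $\log\frac1\veps$, the exponent $2$ can be lowered. The next theorem says by how much, up to constant factors in the saving.

\begin{theorem}\label{thm:range}
For every $0<\alpha<1$ there are $c,C>0$ such that for all $d\ge1$ and $0<\veps<1/4$,
\[
 c\,d\,\veps^{-2+C/d}\ \le\ k_\alpha(d,\veps)\ \le\ C\,d\,\veps^{-2+c/d}.
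\]
In particular, $k_\alpha(d,\veps)=\Theta(\veps^{-2}d)$ for fixed $\alpha$ if and only if $d=\Omega(\log\frac1\veps)$.
\end{theorem}

The upper bound is proved in Section \ref{sec:small} and the lower bound in Section \ref{sec:lower}.

\paragraph{Dependence on $\alpha$.}
For $\alpha\le1/2$ and $d\ge C\log\frac1\veps$, Theorem \ref{thm:main} is optimal in all three parameters at once, up to a factor $\log\frac1\veps$.

\begin{theorem}\label{thm:alpha}
There are absolute constants $c,C>0$ such that if $0<\alpha<1$, $0<\veps<1/4$ and $d\ge C\log\frac1\veps$, then $k_\alpha(d,\veps)\ge c\,d/(\alpha\veps^2\log\frac1\veps)$.
\end{theorem}

As $\alpha\to1$ the dimension cannot stay bounded in general, by \cite{Ope26} and compactness. We do not determine its rate of growth. We also leave open the logarithmic gap in Theorem \ref{thm:alpha} and the exact coefficient of $1/d$ in Theorem \ref{thm:range}.

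\paragraph{Technical contribution.}
The earlier constructions localize the problem by padded partitions. Their clusters are about $d$ times larger than the distances being preserved, so a union bound over a cluster costs $d\log d$. High accuracy costs further factors in $1/\veps$.

Our proof of Theorem \ref{thm:main} uses no partitions. We embed the snowflake isometrically in Hilbert space, apply a single Gaussian matrix with $O(\veps^{-2}d/\ta)$ rows, and then repair the pairs on which it fails. A repair is a sequence of rank-one changes, and its \emph{score} is the logarithm of the corresponding Gaussian likelihood ratio. Scores add up under composition, and one union bound shows that no repair scores much more than its description length. Hence, after a high-scoring repair is performed, every nearby repair has little left to gain. Performing a well-separated family of repairs in parallel therefore reduces the maximum excess of score over length by a constant factor, and we iterate until that excess is a constant. In the final rounds the changes have size about $\veps$, so they can be cut off at a distance that does not depend on $\veps$ or $d$. This is why no logarithmic factor appears.

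Treating rare errors level by level goes back to G\'acs \cite{Gac01}; see also \cite{DRS12}. Our stacks of fresh randomness are the resampling tables of Moser and Tardos \cite{MT10}. For Theorem \ref{thm:range} we cancel most of the error of one embedding by appending an embedding of a perturbed metric, in the spirit of Nash \cite{Nas54}. The lower bounds are reductions to theorems of Alon and Klartag \cite{AK17} and of Alon \cite{Alon03}.

\subsection{Related work}

Table \ref{tab} lists the closest results. Assouad \cite{Ass83} embedded snowflakes of all doubling metrics, with a distortion that depends on $d$ and $\alpha$. Naor and Neiman \cite{NN12} made the dimension independent of $\alpha\ge1/2$, and Ryoo \cite{Ryo26} improved their distortion for subsets of $\ell_2$ as $\alpha\to1$. These results do not give distortion close to $1$. Nearly isometric embeddings of snowflakes of the line are due to Kahane \cite{Kah81} and Talagrand \cite{Tal92}.

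\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Reference & Origin & Distortion & Dimension\\
\hline\hline
\cite{NN12} & doubling, $\alpha>1/2$ & $O((d/\ta)^{1+\theta})$ & $O(d/\theta)$\\
\cite{GK15} & $\ell_2$ & $1+\veps$ & $\tilde O(\veps^{-4}\ta^{-2}d^2)$\\
\cite{BRS11} & $\ell_2$ & $1+\veps$ & $\tilde O(\veps^{-3}\ta^{-2}d)$\\
Theorem \ref{thm:main} & $\ell_2$ & $1+\veps$ & $O(\veps^{-2}\ta^{-1}d)$\\
Theorem \ref{thm:range} & $\ell_2$, fixed $\alpha$ & $1+\veps$ & $\Theta(d)\,\veps^{-2+\Theta(1/d)}$\\
\hline
\end{tabular}
\caption{Euclidean embeddings of $\alpha$-snowflakes; $\theta\in(0,1)$ is arbitrary.}
\label{tab}
\end{table}

\subsection{Applications}

Following \cite{GK15}, take $\alpha=1/2$ and round the image to an $\veps$-net. For a Euclidean set with distances in $[1,R]$, this gives $(1+\veps)$-approximate distance labels of $O(\veps^{-2}d\log(R/\veps))$ bits. Our proof is existential, and we do not claim a polynomial-time construction.

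\section{Preliminaries and tools}\label{sec:prelim}

Throughout, $S\subset\ell_2$ is finite, $|S|\ge2$, and $d\ge\dim S\ge1$. Norms are Euclidean and $\log$ is in base $2$. Constants are absolute unless stated otherwise, and $\poly(m)$ denotes a bound $Cm^C$.

\paragraph{Nets.}
An \emph{$r$-net} is a maximal subset of $S$ with all distances at least $r$. By iterating the doubling property, an $r$-net has at most $(4R/r)^d$ points in any ball of $S$ of radius $R\ge r$.

\paragraph{Schoenberg's theorems \cite{Sch37,Sch38}.}
A symmetric function $P$ on $S\times S$ that vanishes on the diagonal is a squared Euclidean distance if and only if $\sum_{x,y}\mu_x\mu_yP(x,y)\le0$ whenever $\sum_x\mu_x=0$. Moreover, there is a map $\Psi$ from $S$ to a Euclidean space $H$ of dimension $|S|-1$ such that $\|\Psi(x)-\Psi(y)\|=\|x-y\|^\alpha$ and the points $\Psi(x)$ are affinely independent.

\paragraph{Pairs.}
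A \emph{pair} is $p=(x,y)$ with $x\ne y$ in $S$, and $|p|=\|x-y\|$. For a function $F$ on $S$ let $F[p]=(F(x)-F(y))/|p|^\alpha$. The vectors $u_p=\Psi[p]$ have norm $1$. By affine independence, for every $F:S\to\R^k$ there is a linear $G:H\to\R^k$ with $F[p]=Gu_p$ for all $p$. Define
\[
 \Delta(p,q)=\frac{\diam(p\cup q)}{\min\{|p|,|q|\}},\qquad \rho(p,q)=1+\ta\log\Delta(p,q).
\]
Then $\rho\ge1$ and $\rho(p,p)=1$. Also $\Delta(p,r)\le2\Delta(p,q)\Delta(q,r)$, so $\rho$ satisfies the triangle inequality. We extend $\rho$ to sets of pairs by taking the minimum. The next two lemmas are proved in Appendix \ref{sec:A}.

\begin{lemma}\label{lem:decay}
For all pairs $p,q$ we have $|\ip{u_p}{u_q}|\le8\Delta(p,q)^{-\ta}=16\cdot2^{-\rho(p,q)}$.
\end{lemma}

\begin{lemma}\label{lem:tests}
Let $D=8d/\ta$. There is a set $T$ of pairs, called \emph{tests}, such that:
\begin{enumerate}\compactify
\item[(a)] For every $e\in T$ and $R\ge1$, at most $2^{DR}$ tests $f$ satisfy $\rho(e,f)\le R$.
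\item[(b)] For every pair $p$ we can write $u_p=\sum_{e\in T}c_eu_e$ with $\sum_e|c_e|2^{\rho(p,e)/2}=O(1)$.
\end{enumerate}
\end{lemma}

\paragraph{Linear maps.}
For a linear $G:H\to\R^k$ and $E\subseteq T$ let $|G|_E=\max_{e\in E}\|Gu_e\|$. We say that $Z$ has \emph{mass at most $M$ on $E$} if $Z=\sum_{e\in E}z_eu_e\tr$ with $z_e\in\R^k$ and $\sum_e\|z_e\|\le M$. In this case Lemma \ref{lem:decay} gives
\begin{equation}\label{eq:leak}
 \|Zu_p\|\le16M2^{-\rho(p,E)}\qquad\text{for every pair $p$.}
\end{equation}

\section{Dimension Reduction for {\boldmath$\ell_2$}}\label{sec:l2}

We prove a refinement of Theorem \ref{thm:main} that also controls inner products.

\begin{theorem}\label{thm:bilinear}
For every $0<\veps<1/4$ there is $F:S\to\ell_2^k$ with $k=O(\veps^{-2}d/\ta)$ such that
\[
 \big|\ip{F[p]}{F[q]}-\ip{u_p}{u_q}\big|\le\veps\,2^{\rho(p,q)/2}\qquad\text{for all pairs $p,q$.}
\]
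\end{theorem}

Taking $p=q$ gives $\big|\|F[p]\|^2-1\big|\le\sqrt2\,\veps$, and Theorem \ref{thm:main} follows by rescaling $\veps$ and $F$. For the proof, let $\eta$ be $\veps$ divided by a large absolute constant, and put $k=\lceil3D/\eta^2\rceil$.

\subsection{Local repairs}

\begin{description}
\item[States.]
A \emph{state} $X=(G,\xi)$ consists of a linear map $G:H\to\R^k$ and, for each test, an infinite stack of vectors in $\R^k$ of norm at most $2$. Let $\gamma$ be the law of a matrix with independent $N(0,1/k)$ entries. In a \emph{random state}, $G\sim\gamma$ and the stack entries are $N(0,I/k)$ vectors conditioned to have norm at most $2$, all independent.

\item[Letters.]
A \emph{letter} is a triple $a=(e,f,s)$ with $e,f\in T$ and $s=\pm1$. It replaces $G$ by $GA_a$, where $A_a=I+s\eta\,u_eu_f\tr$. Its \emph{score} at $G$ is
\begin{equation}\label{eq:score}
 \sigma_a(G)=\eta^{-2}\Big(\ln\big(1+s\eta\ip{u_e}{u_f}\big)-s\eta\ip{Gu_e}{Gu_f}-\tfrac12\eta^2\|Gu_e\|^2\Big).
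\end{equation}

\item[Plain words.]
A \emph{plain word} is a sequence $v=a_1\cdots a_m$ of $1\le m\le1/(10\eta)$ letters. It applies them in order, replacing $G$ by $GA_v$ with $A_v=A_{a_1}\cdots A_{a_m}$. Its score is the sum of the scores of its letters, each evaluated just before that letter is applied. Let $E(v)$ be the set of tests occurring in $v$.

\item[Damped words.]
A \emph{damped word} is a nonempty finite sequence of plain words, called its \emph{blocks}, which act in order. A block $v$ pops a vector $g_e$ from the stack of each $e\in E(v)$ and replaces $G$ by
\[
 \Big(GA_v+\sum_{e\in E(v)}g_eu_e\tr\Big)C_v,\qquad\text{where } C_v=\Big(I+\sum_{e\in E(v)}u_eu_e\tr\Big)^{-1/2}.
\]
The score of the word is the sum of the scores of its blocks, each evaluated as a plain word just before that block is applied.

\item[Cost.]
Let $w$ be a word of either kind with $m$ letters, and list its tests in order, with repetitions, as $e_1,\dots,e_{2m}$. Let $E(w)$ be the set of these tests. Define $\cost(w)$ as the least weight of a spanning tree on $\{1,\dots,2m\}$, where the edge $ij$ has weight $\lceil\rho(e_i,e_j)\rceil+\lceil\log|i-j|\rceil$. Note that $\cost(w)\ge m$.
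\end{description}

We write $X^w=(G^w,\xi^w)$ for the result of applying $w$ to $X$, and $\sigma_w(X)$ for its score. For words of the same kind whose concatenation is a word,
\begin{equation}\label{eq:cocycle}
 \sigma_{ww'}(X)=\sigma_w(X)+\sigma_{w'}(X^w).
\end{equation}

\begin{lemma}\label{lem:start}
For every sufficiently large $t$ (depending on $S$) there is a state $X$ such that $\sigma_w(X)\le\cost(w)+t$ for all damped words $w$.
\end{lemma}

\begin{proof}
The measure $\gamma$ has density proportional to $\exp(-k\|G\|_{\rm HS}^2/2)$, and
\[
 \eta^2\sigma_a(G)=\ln\det A_a-\tfrac12\big(\|GA_a\|_{\rm HS}^2-\|G\|_{\rm HS}^2\big).
\]
By a change of variables, $\int\ee^{k\eta^2\sigma_a(G)}\varphi(GA_a)\,d\gamma=\int\varphi\,d\gamma$ for every measurable $\varphi\ge0$. If the $g_e$ are independent unconditioned $N(0,I/k)$ vectors, then the operation $G\mapsto(G+\sum g_eu_e\tr)C_v$ preserves $\gamma$. So with unconditioned stacks we would have $\E\,\ee^{k\eta^2\sigma_w}=1$. A word with $m$ letters pops at most $2m$ entries, and by Markov's inequality the conditioning multiplies the density of each by at most $4/3$. Hence $\E\,\ee^{k\eta^2\sigma_w(X)}\le2^m$ for a random state $X$.

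Next we count the damped words of cost $c$ with a given first test. Root an optimal tree at position $1$. There are at most $4^c$ choices for its shape as a plane tree and $2^c$ for its edge weights. Along an edge of weight $\omega$, there are at most $4^\omega$ choices for the position of the child, and at most $2^{D\omega}$ for its test by Lemma \ref{lem:tests}(a). The signs and the division into blocks contribute at most $2^c$ each. The total is at most $2^{(D+7)c}$. Since $D\ge16$, the probability that some word violates the claim is at most
\[
 |T|\sum_{c\ge1}2^{(D+8)c}\ee^{-3D(c+t)}\le|T|\,\ee^{-3Dt},
\]
which is less than $1$ for large $t$.
\end{proof}

The purpose of damping is to make long words depend only polynomially on their input.

\begin{lemma}\label{lem:stable}
Let $w$ be a word with $m$ letters and $E=E(w)$. Put $\kappa=\eta$ if $w$ is plain and $\kappa=1$ if $w$ is damped. Let $X,X'$ be states with matrices $G,G'$ whose stacks agree on $E$, and suppose $|G|_E,|G'|_E\le K$, where $K\ge1$. Then:
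\begin{enumerate}\compactify
\item[(a)] $G^w-G$ has mass at most $\kappa K\poly(m)$ on $E$;
\item[(b)] $\|(G^w-G)-(G'^w-G')\|_\op\le\poly(m)\,|G-G'|_E$;
\item[(c)] $|\sigma_w(X)-\sigma_w(X')|\le\eta^{-1}K\poly(m)\,|G-G'|_E$.
\end{enumerate}
\end{lemma}

\begin{proof}
A letter adds $s\eta(Gu_e)u_f\tr$ to $G$, so it multiplies $|G|_E$ and $|G-G'|_E$ by at most $1+\eta$. For a plain word $(1+\eta)^m\le2$, and the three claims follow by summing over its letters.

Now let $w$ be damped. We first show that $B_v=A_vC_v$ is a contraction for each block $v$. For $x\in H$ put $\nu(x)=\max_{e\in E(v)}|\ip{u_e}{x}|$. Each letter $a$ of $v$ satisfies
\[
 \nu(A_ax)\le(1+\eta)\nu(x),\qquad\|A_ax\|^2\le\|x\|^2+3\eta\,\nu(x)^2.
\]
As $v$ has at most $1/(10\eta)$ letters, $\|A_vx\|^2\le\|x\|^2+0.3\,\ee^{0.2}\nu(x)^2\le\|C_v^{-1}x\|^2$. Thus $\|B_v\|_\op\le1$.

Say that an operator on $H$ has \emph{weight} at most $M$ if it equals $\sum_{e,f\in E}c_{ef}u_eu_f\tr$ with $\sum|c_{ef}|\le M$. Weight is submultiplicative, so $A_v-I$ has weight at most $\ee^{0.1}-1\le1$. Let $U$ be the matrix with columns $u_e$, $e\in E(v)$. Then $C_v-I=-U\phi(U\tr U)U\tr$, where $\phi(\lambda)=(1-(1+\lambda)^{-1/2})/\lambda\in[0,\frac12]$. So $C_v-I$ has weight at most $2m^2$, and $B_v-I$ has weight at most $6m^2$.

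Let $B_1,B_2,\dots$ be these operators for the successive blocks of $w$. The identity $B_1\cdots B_l-I=\sum_{i\le l}(B_i-I)B_{i+1}\cdots B_l$ shows that for every linear $Y:H\to\R^k$,
\[
 \|Y(B_1\cdots B_l-I)\|_\op\le6m^3|Y|_E.
\]
After $l$ blocks the matrix is $GB_1\cdots B_l+N_l$, where $N_l$ depends only on $w$ and the stacks on $E$. Moreover $\|N_l\|_\op\le4m$, since $N_l$ is a sum of at most $2m$ terms $g_eu_e\tr$, each multiplied by a contraction. This proves (b). It also shows that between blocks, $|G|_E$ stays below $K\poly(m)$ and $|G-G'|_E$ stays below $\poly(m)$ times its initial value. Now (c) follows from the plain case applied to each block. Finally, (a) follows because a block adds $G(B_v-I)+\sum g_eu_e\tr C_v$ to the current matrix $G$, and this has mass at most $K\poly(m)$ on $E$.
\end{proof}

\subsection{Gluing repairs}

We cannot simply add up many distant repairs, because the decay in Lemma \ref{lem:decay} is much slower than the growth in Lemma \ref{lem:tests}(a). We truncate them first. This is the step that makes the embedding a nonlinear function of $\Psi(x)$ in any dimension-free sense: the truncated maps are controlled on the vectors $u_p$, but not in operator norm.

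\begin{lemma}\label{lem:glue}
Let $R\ge2$, and let $E_1,\dots,E_n\subseteq T$ satisfy $\rho(E_i,E_j)>3R$ for $i\ne j$. Let $Z_i$ have mass at most $M$ on $E_i$. Then there is a linear $Z:H\to\R^k$ such that for every pair $p$,
\[
 \Big\|Zu_p-\sum_{i:\ \rho(p,E_i)\le R}Z_iu_p\Big\|=O(M2^{-R/2}).
\]
The sum has at most one term.
\end{lemma}

\begin{proof}
The last assertion is the triangle inequality. For a test $e=(a,a')$ put $\ell=2^{R/\ta}|e|$ and
\[
 h(x)=\ip{u_e}{\Psi(x)-\Psi(a)},\qquad\chi(x)=\min\big\{1,\max\{0,2-\|x-a\|/\ell\}\big\},\qquad h_e=\chi h.
\]
We claim that for every pair $p$,
\begin{equation}\label{eq:trunc}
 |h_e[p]-\ip{u_e}{u_p}|=O(2^{-R}),\qquad|h_e[p]|=O(2^{-\rho(e,p)}).
\end{equation}
We may assume $p=(x,y)$ with $\|x-a\|\le\|y-a\|$. Then
\[
 h_e[p]=\chi(y)\ip{u_e}{u_p}+r,\qquad r=(\chi(x)-\chi(y))\,h(x)\,|p|^{-\alpha}.
\]
If $\chi(y)<1$ then $\Delta(e,p)\ge\ell/|e|$, so $|\ip{u_e}{u_p}|\le8\cdot2^{-R}$. By Lemma \ref{lem:decay} it remains to show that $r$ obeys both bounds in \eqref{eq:trunc}. If $r\ne0$ then $0<\|x-a\|\le2\ell$, and Lemma \ref{lem:decay} for the pair $(x,a)$ gives $|h(x)|\le8\|x-a\|^{\alpha-\ta}|e|^{\ta}\le16\,\ell^\alpha2^{-R}$. Since $|\chi(x)-\chi(y)|\le\min\{1,|p|/\ell\}$,
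\[
 |r|\le16\cdot2^{-R}\min\{|p|/\ell,\ \ell/|p|\}^{\ta}.
\]
Also $\diam(e\cup p)\le4\max\{\ell,|p|\}$, whence $\Delta(e,p)\le4\cdot2^{R/\ta}\max\{|p|/\ell,\ell/|p|\}$. This proves \eqref{eq:trunc}.

Write $Z_i=\sum_{e\in E_i}z_eu_e\tr$, and let $Z$ be the linear map with $Zu_p=\sum_i\sum_{e\in E_i}h_e[p]\,z_e$ for all $p$. Fix $p=(x,y)$. An index $i$ with $\rho(p,E_i)\le R$ contributes $Z_iu_p$, up to an error $O(M2^{-R})$. To bound the contribution of the other indices, divide their tests into classes according to the integer $j=\lfloor\ta\log(|e|/|p|)\rfloor$. A test in class $j$ has $\rho(e,p)\ge\max\{R,|j|\}$.

Suppose that $e,f$ are in the same class, $|e|\le|f|$, and $h_e(x),h_f(x)\ne0$. Then $\diam(e\cup f)\le6\cdot2^{(R+1)/\ta}|e|$, so $\rho(e,f)\le3R$, and $e,f$ belong to the same $E_i$. The same holds for $y$. Thus at most two indices contribute to each class. By \eqref{eq:trunc}, the total is $O(M)\sum_{j\in\mathbb Z}2^{-\max\{R,|j|\}}=O(M2^{-R/2})$.
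\end{proof}

\subsection{Proof of Theorem \ref{thm:bilinear}}

Let $t_0$ be a large absolute constant. For $t\ge t_0$ put $L(t)=t^{4\log t}$, so that $L(3t/2)\ge t^4L(t)$. A state $X$ is \emph{$t$-tame} for one kind of words (plain or damped) if
\[
 \sigma_w(X)\le(1+1/t)\cost(w)+t\qquad\text{for all $w$ of that kind with }\cost(w)\le L(t).
\]
The one-letter word $(e,e,-1)$ has cost $1$. By \eqref{eq:score}, a $t$-tame state of either kind therefore satisfies
\begin{equation}\label{eq:norm}
 \|Gu_e\|^2\le4+2\eta(t+2)\le t\qquad\text{for all }e\in T.
\end{equation}

\begin{lemma}\label{lem:step}
Let $t\ge t_0$ and $t^+=3t/2$.
\begin{enumerate}\compactify
\item[(a)] Suppose $t\ge t_0\log\frac1\eta$. If some state is $t^+$-tame for damped words, then some state is $t$-tame for damped words.
\item[(b)] Suppose $L(t^+)\le1/(10\eta)$. If $(G,\xi)$ is $t^+$-tame for plain words, then there is a state $(G^*,\xi)$ that is $t$-tame for plain words and has $|G^*-G|_T\le\eta\poly(t)$.
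\end{enumerate}
\end{lemma}

\begin{proof}
We prove both parts together. All words are of the relevant kind, and $\kappa$ is as in Lemma \ref{lem:stable}. Let $X=(G,\xi)$ be $t^+$-tame. Put
\[
 L=L(t),\qquad\Lambda=L(t^+),\qquad R=\lceil C_1\log(\kappa\Lambda/\eta)\rceil,
\]
where $C_1\ge2$ is a large absolute constant that does not depend on $t_0$. If $t_0$ is large enough in terms of $C_1$, then $R\le t/100$ in both (a) and (b).

\emph{Construction.} Call a word $w$ \emph{bad} if $\cost(w)\le L$ and $\sigma_w(X)>(1+1/t)\cost(w)+t-1$. Since $1/t-1/t^+=1/(3t)$, tameness shows that a bad word has cost at most $3t^2$. Choose a maximal family of bad words $w_1,\dots,w_n$ such that $\rho(E(w_i),E(w_j))>3R$ for $i\ne j$. In particular, the sets $E(w_i)$ are disjoint.

By \eqref{eq:norm} and Lemma \ref{lem:stable}(a), $Z_i=G^{w_i}-G$ has mass at most $\kappa\poly(t)$ on $E(w_i)$. Let $Z$ be given by Lemma \ref{lem:glue}, and put $G^*=G+Z$. Let $X^*$ be the state with matrix $G^*$ in which the pops of all the words $w_i$ have been performed. By Lemma \ref{lem:glue} and \eqref{eq:leak}, $|G^*-G|_T\le\kappa\poly(t)$. It remains to show that $X^*$ is $t$-tame.

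\emph{The relevant repairs.} Fix a word $w$ with $\cost(w)\le L$. Let $J$ be the set of indices $i$ with $\rho(E(w_i),E(w))\le R$. If there is no such index and $w$ is bad, let $J$ consist instead of one index with $\rho(E(w_i),E(w))\le3R$, which exists by maximality. Each test of $w$ is within $R$ of at most one set $E(w_i)$, so $s=|J|\le2L$. Renumber so that $J=\{1,\dots,s\}$, and put $W=w_1\cdots w_sw$.

This concatenation has at most $L+6t^2L\le\Lambda$ letters, so it is a word also in case (b). Join an optimal tree of each $w_i$ to an optimal tree of $w$ by one edge, of weight at most $3R+\lceil\log2\Lambda\rceil\le4R$. This gives
\begin{equation}\label{eq:cost}
 \cost(W)\le\cost(w)+\sum_{i\le s}\big(\cost(w_i)+4R\big)\le t^4L\le\Lambda.
\end{equation}

\emph{Parallel and sequential repairs nearly agree.} Let $X_0=X$ and $X_i=X_{i-1}^{w_i}$ for $i\le s$, with matrices $G_i$. By Lemma \ref{lem:stable}(a) applied to $w_1\cdots w_i$, we have $|G_i|_T\le\poly(\Lambda)$. Applying the same bound to $w_i$ alone, $Z_i'=G_i-G_{i-1}$ has mass at most $\kappa\poly(\Lambda)$ on $E(w_i)$. By \eqref{eq:leak},
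\[
 |G_{i-1}-G|_{E(w_i)}\le\kappa\poly(\Lambda)2^{-3R}.
\]
The stacks of $X_{i-1}$ and $X$ agree on $E(w_i)$, so Lemma \ref{lem:stable}(b),(c) yields
\begin{equation}\label{eq:seq}
 \|Z_i'-Z_i\|_\op\le\kappa\poly(\Lambda)2^{-3R},\qquad
 |\sigma_{w_i}(X_{i-1})-\sigma_{w_i}(X)|\le\tfrac\kappa\eta\poly(\Lambda)2^{-3R}.
\end{equation}
Now $G^*-G_s=(Z-\sum_{i\le s}Z_i)+\sum_{i\le s}(Z_i-Z'_i)$. The set $J$ contains every index $i$ for which $E(w_i)$ is within $R$ of a test of $w$. Hence Lemma \ref{lem:glue}, \eqref{eq:leak} and \eqref{eq:seq} give
\[
 |G^*-G_s|_{E(w)}\le\kappa\poly(\Lambda)2^{-R/2}.
\]
For the same reason, the stacks of $X^*$ and $X_s$ agree on $E(w)$. So by Lemma \ref{lem:stable}(c), the scores $\sigma_w(X^*)$ and $\sigma_w(X_s)$ differ by at most $\frac\kappa\eta\poly(\Lambda)2^{-R/2}$. For large $C_1$, this error and the $s$ score errors in \eqref{eq:seq} add up to at most $1$. By \eqref{eq:cocycle},
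\begin{equation}\label{eq:key}
 \sigma_w(X^*)\le\sigma_W(X)-\sum_{i\le s}\sigma_{w_i}(X)+1.
\end{equation}

\emph{Conclusion.} If $s=0$, then $W=w$ is not bad, and \eqref{eq:key} is the required bound. If $s\ge1$, we use the tameness of $X$ for the word $W$, together with \eqref{eq:cost} and the badness of $w_1,\dots,w_s$:
\[
 \sigma_w(X^*)\le(1+1/t)\cost(w)+t^++1-s(t-1-8R)\le(1+1/t)\cost(w)+t.\qedhere
\]
\end{proof}

Put $t_j=(3/2)^jt_0$, and let $j^*$ be the least index with $t_{j^*}\ge t_0\log\frac1\eta$. Then $\log L(t_{j^*})=O((\log\log\frac1\eta)^2)$. Since $\eta$ is below a small absolute constant, $L(t_{j^*})\le1/(10\eta)$. The embedding is obtained in three steps.

\begin{description}\compactify
\item[Step 1 (Gaussian start):] By Lemma \ref{lem:start}, for some $j\ge j^*$ there is a state that is $t_j$-tame for damped words.
\item[Step 2 (Damped repairs):] Repeated use of Lemma \ref{lem:step}(a) gives a state that is $t_{j^*}$-tame for damped words. It is also $t_{j^*}$-tame for plain words, because a plain word has the same cost and score as the corresponding one-block damped word.
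\item[Step 3 (Plain repairs):] Starting from this state, repeated use of Lemma \ref{lem:step}(b) gives matrices $G^{(j^*)},\dots,G^{(0)}$, where $G^{(j)}$ is $t_j$-tame for plain words. Put $G=G^{(0)}$ and $F=G\circ\Psi$.
\end{description}

Summing the changes in Step 3 gives $|G-G^{(j)}|_T\le\eta\poly(t_j)$. Write $\err_G(p,q)=\ip{Gu_p}{Gu_q}-\ip{u_p}{u_q}$. We claim that
\begin{equation}\label{eq:final}
 |\err_G(e,f)|=O(\eta\,2^{\rho(e,f)/2})\qquad\text{for all }e,f\in T.
\end{equation}
Let $\rho=\rho(e,f)$. If $\rho>t_{j^*}$, then $\eta2^{\rho/2}\ge1$, and \eqref{eq:final} follows from \eqref{eq:norm} with $t=t_0$. Otherwise let $j\le j^*$ be the least index with $t_j\ge\rho$, so that $t_j=O(\rho)$. The one-letter words $(e,f,s)$ have cost $\lceil\rho\rceil\le L(t_j)$. By \eqref{eq:score} and \eqref{eq:norm}, their scores at $G^{(j)}$ are $-s\,\err_{G^{(j)}}(e,f)/\eta+O(t_j)$. Tameness for both signs gives $|\err_{G^{(j)}}(e,f)|=O(\eta t_j)$. Hence $|\err_G(e,f)|\le\eta\poly(t_j)=O(\eta2^{\rho/2})$, which proves \eqref{eq:final}.

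Finally, for arbitrary pairs $p,q$, expand $u_p$ and $u_q$ by Lemma \ref{lem:tests}(b). By bilinearity, \eqref{eq:final} and the inequality $\rho(e,f)\le\rho(p,e)+\rho(p,q)+\rho(q,f)$, we get $|\err_G(p,q)|=O(\eta2^{\rho(p,q)/2})$. This proves Theorem \ref{thm:bilinear}. \qed

\section{Extension to Small Doubling Dimension}\label{sec:small}

We now prove the upper bound in Theorem \ref{thm:range}. The main point is that a snowflake stays Euclidean under a nearly arbitrary small, slowly varying perturbation. To show this we need a partition of unity whose quadratic form is dominated by Gaussian kernels. For $\mu\in\R^S$ and $\lambda>0$, write $Q_\mu(\lambda)=\sum_{x,y}\mu_x\mu_y\ee^{-\lambda\|x-y\|^2}\ge0$.

\begin{lemma}\label{lem:partition}
Let $s>0$, let $N$ be an $(s/3)$-net of $S$, and let $n\ge Cd$ be an integer, where $C$ is a large absolute constant. There are functions $\psi_a:S\to[0,1]$, $a\in N$, such that for all $x,y\in S$ and $\mu\in\R^S$:
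\begin{enumerate}\compactify
\item[(a)] $\sum_a\psi_a(x)\le1$ and $\sum_{a:\|a-x\|\le s}\psi_a(x)\ge1-\ee^{-n/30}$;
\item[(b)] $\sum_a|\psi_a(x)-\psi_a(y)|\le8n\|x-y\|/s$;
\item[(c)] $\sum_a\big(\sum_x\mu_x\psi_a(x)\big)^2\le3^{12n}\sum_{i=n}^{6n}Q_\mu(i/s^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $s=1$ and $S\subset\R^m$. Let $V_a\subseteq\R^m$ be the Voronoi cell of $a\in N$, and let $g\sim N(0,I/2n)$. Define
\[
 \pi_a(x)=\Pr[x+g\in V_a],\qquad q_a(x)=\ee^{-\|x-a\|^2},\qquad\psi_a=\pi_a\cdot B(q_a),
\]
where $B(q)=\Pr[\mathrm{Bin}(6n,q)\ge n]$. Expanding the binomial tail gives $B(q)=\sum_{i=n}^{6n}b_iq^i$ with $\sum|b_i|\le3^{6n}$.

We have $\sum_a\pi_a=1$. If $\|a-x\|>1$, then the convex set $V_a$ is at distance at least $(\|a-x\|-\frac13)/2\ge\|a-x\|/3$ from $x$, so $\pi_a(x)\le\ee^{-n\|a-x\|^2/9}$. These terms sum to at most $\sum_{j\ge0}2^{(j+5)d}\ee^{-4^jn/9}\le\ee^{-n/20}$. If $\|a-x\|\le1$, then $q_a(x)\ge1/\ee$, and Hoeffding's inequality gives $B(q_a(x))\ge1-\ee^{-n/3}$. This proves (a).

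The laws of $x+g$ and $y+g$ are at $L_1$ distance at most $\sqrt{2n}\,\|x-y\|$. Also, $B$ is $6n$-Lipschitz on $[0,1]$ and $q_a$ is $1$-Lipschitz. This proves (b).

For (c), let $\phi_x\in L_2(\R^m)$ be the unit vector proportional to $z\mapsto\ee^{-2n\|z-x\|^2}$. The product $\phi_x\phi_y$ equals $\ee^{-n\|x-y\|^2}$ times the density of $(x+y+g)/2$. Let $f_a$ be $\phi_a$ times the indicator of $(a+V_a)/2\subseteq V_a$. The vectors $f_a$ are orthogonal, have norm at most $1$, and satisfy $\ip{\phi_x}{f_a}=q_a(x)^n\pi_a(x)$. Given $i\ge n$, choose unit vectors $\phi'_x$ with $\ip{\phi'_x}{\phi'_y}=\ee^{-(i-n)\|x-y\|^2}$. Bessel's inequality for the vector $\sum_x\mu_x\,\phi_x\otimes\phi'_x$ and the orthogonal family $f_a\otimes\phi'_a$ reads
\[
 \sum_a\Big(\sum_x\mu_x\,q_a(x)^i\pi_a(x)\Big)^2\le Q_\mu(i).
\]
Now (c) follows from the expansion of $B$ and the triangle inequality in $\R^N$.
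\end{proof}

\begin{lemma}\label{lem:flex}
For every $0<\beta<1$ there is $C_\beta\ge1$ with the following property. Let $0<\delta\le1/4$. Let $h$ be a symmetric function on pairs such that $|h|\le1$, and
\[
 |h(x,y)-h(x',y')|\le\omega\qquad\text{whenever }\|x-x'\|,\|y-y'\|\le\delta\|x-y\|.
\]
Then for every $0<\tau\le\delta^{C_\beta d}$ there is $\Theta:S\to\ell_2$ such that for every pair $(x,y)$,
\[
 \Big|\frac{\|\Theta(x)-\Theta(y)\|^2}{\|x-y\|^{2\beta}}-1-\tau h(x,y)\Big|\le C_\beta\,\tau(\omega+\delta).
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\beta$. Choose an integer $n=O(d\log\frac1\delta)$, large enough for Lemma \ref{lem:partition}, such that $\zeta=\ee^{-n/30}$ satisfies $\zeta^{1-\beta}(n/\delta)^2\le\delta$. For each $r>0$ apply that lemma with $s=\delta r/2$. We choose the nets greedily in a fixed order, so that everything below is measurable in $r$. For net points $a,b$, put $c_r(a,b)=\|a-b\|^{2\beta}h(a,b)$ if $r\le\|a-b\|<\ee r$, and $c_r(a,b)=0$ otherwise. Thus $|c_r|\le8r^{2\beta}$. Define
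\begin{align*}
 W_r(x,y)&=\sum_{a,b}c_r(a,b)\psi_a(x)\psi_b(y),\\
 P_r(x,y)&=W_r(x,y)-\tfrac12W_r(x,x)-\tfrac12W_r(y,y)\\
 &=-\tfrac12\sum_{a,b}c_r(a,b)\big(\psi_a(x)-\psi_a(y)\big)\big(\psi_b(x)-\psi_b(y)\big),
\end{align*}
and $P=\int_0^\infty P_r\,dr/r$. We show that $\|x-y\|^{2\beta}+\tau P(x,y)$ has the required values and is a squared Euclidean distance.

\emph{The values.} Fix a pair $(x,y)$ and let $\ell=\|x-y\|$. By Lemma \ref{lem:partition}(a), restricting the sum for $W_r(x,y)$ to $\|a-x\|\le s$ and $\|b-y\|\le s$ changes it by $O(\zeta r^{2\beta})$. The same applies to $W_r(x,x)$ and $W_r(y,y)$, whose restricted sums vanish since $2s<r$.

If $r>2\ell$, the restricted sum for $W_r(x,y)$ vanishes too. Using also Lemma \ref{lem:partition}(b), we get $|P_r(x,y)|=O(r^{2\beta})\min\{\zeta,(n\ell/\delta r)^2\}$. So these values of $r$ contribute
\[
 O\big(\zeta^{1-\beta}(n/\delta)^{2\beta}\ell^{2\beta}\big)=O(\delta\ell^{2\beta})
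\]
to $P(x,y)$.

If $r\le2\ell$, then $s\le\delta\ell$. In the restricted sum, $\|a-b\|$ is within $2\delta\ell$ of $\ell$, and $\|a-b\|^{2\beta}h(a,b)=\ell^{2\beta}(h(x,y)+O(\omega+\delta))$. Outside a set of values $r$ of $dr/r$-measure $O(\delta)$, the condition $r\le\|a-b\|<\ee r$ is equivalent, for all these $a,b$, to $r\le\ell<\ee r$. The last condition defines a set of measure $1$. On the exceptional set we use $|P_r|=O(\ell^{2\beta})$. Altogether,
\[
 P(x,y)=\ell^{2\beta}\big(h(x,y)+O(\omega+\delta)\big).
\]

\emph{Schoenberg's criterion.} Let $\sum_x\mu_x=0$, and put $\mathcal N=-\sum_{x,y}\mu_x\mu_y\|x-y\|^{2\beta}\ge0$. Each row of the symmetric matrix $c_r$ has at most $(72/\delta)^d$ nonzero entries. By Lemma \ref{lem:partition}(c),
\[
 \sum_{x,y}\mu_x\mu_yP_r(x,y)=\sum_{x,y}\mu_x\mu_yW_r(x,y)\le8r^{2\beta}(72/\delta)^d\,3^{12n}\sum_{i=n}^{6n}Q_\mu\Big(\frac{4i}{\delta^2r^2}\Big).
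\]
By scaling, $\int_0^\infty r^{2\beta}(1-\ee^{-A/r^2})\,dr/r=c_\beta A^\beta$ for a finite constant $c_\beta$. Hence $\int_0^\infty r^{2\beta}Q_\mu(A/r^2)\,dr/r=c_\beta A^\beta\mathcal N$. It follows that $\sum\mu_x\mu_yP(x,y)\le\delta^{-C_\beta d}\mathcal N$ for large enough $C_\beta$. Therefore $\sum\mu_x\mu_y(\|x-y\|^{2\beta}+\tau P(x,y))\le0$, as required.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:range}]
Constants may now depend on $\alpha$. Let $\veps_0$ be sufficiently small in terms of $\alpha$, and put
\[
 \beta=\sqrt\alpha,\qquad\tau=\sqrt{\veps_0},\qquad\delta=\tau^{1/(C_\beta d)},\qquad c=\alpha/(4C_\beta).
\]
Then $\delta^{\alpha/2}=\veps_0^{c/d}$. We construct an embedding of dimension $O(d/\veps_0^2)$ and distortion $1+O(\veps_0^{1+c/d})$. This suffices: we may take $\veps_0$ to be a small constant times $\veps^{1/(1+c/d)}$, and $2/(1+c/d)\le2-c/d$.

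Let $F$ be given by Theorem \ref{thm:bilinear} with parameter $\veps_0$. If $\delta>1/4$, then $\veps_0^{c/d}\ge1/2$ and $F$ is already good enough. So assume $\delta\le1/4$. Put $h(p)=(1-\|F[p]\|^2)/(2\veps_0)$, so that $|h|\le1$.

We check that $h$ varies slowly. Let $p=(x,y)$, $p'=(x',y)$ and $q=(x',x)$, with $|q|\le2\delta|p|$. Then $|p'|^\alpha u_{p'}=|p|^\alpha u_p+|q|^\alpha u_q$ and $2^{\rho(p,q)/2}\le2(|p|/|q|)^{\alpha/2}$. Expanding the quadratic form $\err$ and using Theorem \ref{thm:bilinear}, we obtain $|h(p')-h(p)|=O(\delta^{\alpha/2})$. Moving the two endpoints one at a time, we see that Lemma \ref{lem:flex} applies with $\omega=O(\delta^{\alpha/2})$.

Let $\Theta$ be the resulting map. Since $\tau$ is small, the distances in $\Theta(S)$ are within a factor $2$ of $\|x-y\|^\beta$, so $\dim\Theta(S)=O(d)$. Apply Theorem \ref{thm:main} to $\Theta(S)$ with exponent $\beta$ and parameter $\veps_0$, and compose with $\Theta$. This gives a map $F'$ on $S$ of dimension $O(d/\veps_0^2)$. As $\beta^2=\alpha$ and $\veps_0=\tau^2\le\tau\delta^{\alpha/2}$,
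\[
 \|F'[p]\|^2=\big(1+\tau h(p)+O(\tau\delta^{\alpha/2})\big)^\beta\big(1+O(\veps_0)\big)=1+\beta\tau h(p)+O(\tau\delta^{\alpha/2}).
\]
Put $\theta=2\veps_0/(\beta\tau)$. In the direct sum $\Phi=F\oplus\sqrt\theta\,F'$ the terms involving $h$ cancel:
\[
 \|\Phi[p]\|^2=1-2\veps_0h(p)+\theta\,\|F'[p]\|^2=1+\theta+O(\veps_0^{1+c/d}).\qedhere
\]
\end{proof}

\section{Lower Bounds}\label{sec:lower}

Both lower bounds spread a hard configuration over a low-dimensional set. By comparing volumes, the ball of radius $n^{1/m}$ in $\R^m$ contains points $g_1,\dots,g_n$ at mutual distances at least $1$. If $z_1,\dots,z_n\in\ell_2$ have norm at most $1$, then $(g_i,z_i)\mapsto g_i$ has distortion at most $\sqrt5$. So there is an absolute constant $C_2$ such that every union of at most two sets of the form $\{(g_i,z_i)\}_{i\le n}$ has doubling dimension at most $C_2m$. For $d\ge C_2$ we take $m=\lfloor d/C_2\rfloor$.

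We also use the \emph{volume bound}: $n$ points in $\ell_2^k$ whose distances are within a constant factor of each other force $k=\Omega(\log n)$.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:range}]
For $d<C_2$ the claim is trivial when $C\ge2C_2$, so assume $d\ge C_2$. Write $k=k_\alpha(d,\veps)$. The volume bound for $2^m$ points $g_i$ gives $k=\Omega(m)$.

Let $f(n,k,\veps)$ be the least number of bits from which one can recover, with additive error $\veps$, all squared distances among $n$ arbitrary points of the unit ball of $\ell_2^k$. For $n^{-0.49}\le\veps\le0.1$, Alon and Klartag \cite[Theorem 1.1]{AK17} prove that
\begin{align*}
 f(n,k,\veps)&=\Theta(n\veps^{-2}\ln n)&&\text{if }\veps^{-2}\ln n\le k\le n,\\
 f(n,k,\veps)&=\Theta\big(nk\ln(2+\veps^{-2}k^{-1}\ln n)\big)&&\text{if }\ln n\le k\le\veps^{-2}\ln n.
\end{align*}
Put
\[
 n=\lceil2^m\veps^{-3}\rceil,\qquad\Gamma=10\veps^{-3/m},\qquad\veps'=7\veps\Gamma^2/\alpha,\qquad A=\veps^2/\veps'^4.
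\]
Then $A=\Theta(\alpha^4\veps^{-2+24/m})$, so it suffices to show $k=\Omega(Am)$. We may assume that $A$ exceeds a large absolute constant. In particular $\veps\le\veps'\le0.1$.

Let $k'=\max\{k,\lceil\ln n\rceil\}$. For any $z_1,\dots,z_n$ in the unit ball, the set $S=\{(g_i,z_i)/\Gamma\}$ has diameter at most $1$ and $\dim S\le d$. Embed its snowflake in $\ell_2^{k'}$, translate one point to the origin, and scale by $1/2$. The image lies in the unit ball. From $f(n,k',\veps)$ bits we thus recover all values $\|x-y\|^{2\alpha}$, for $x,y\in S$, with error $7\veps$. This determines $\|x-y\|^2$ with error $7\veps/\alpha$, and hence $\|z_i-z_j\|^2$ with error $\veps'$, because the $g_i$ are fixed. So $f(n,n,\veps')\le f(n,k',\veps)$.

Consequently, either $k'>\veps^{-2}\ln n$, or
\[
 \veps'^{-2}\ln n=O\big(k'\ln(2+\veps^{-2}k'^{-1}\ln n)\big)=O\big(\sqrt{k'\veps^{-2}\ln n}\,\big).
\]
In both cases $k'=\Omega(A\ln n)$. As $A$ is large, $k'=k$, and so $k=\Omega(Am)$.
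\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alpha}]
Take $n=\lceil2^{m/\alpha}\rceil$. By the assumption on $d$, we have $n\ge\veps^{-2}$. Let $S$ consist of the points $x_i^\pm=(g_i,\pm z_i)$, where the $z_i$ are orthonormal. All snowflaked distances in $S$ lie in $[1,10]$. The volume bound gives $k=\Omega(d/\alpha)$, which suffices if $\veps\ge1/600$.

Otherwise, let $\Phi:S\to\ell_2^k$ satisfy the inequalities of Theorem \ref{thm:main}, and put $v_i=\Phi(x_i^+)-\Phi(x_i^-)$. Then $\|v_i\|\ge1$. For $i\ne j$ the four distances $\|x_i^\pm-x_j^\pm\|$ are equal, so polarization gives $|\ip{v_i}{v_j}|\le300\veps$. Alon \cite[Theorem 9.3]{Alon03} proved that an $n\times n$ matrix with unit diagonal and off-diagonal entries of absolute value at most $\delta\in(n^{-1/2},\frac12)$ has rank $\Omega(\log n/(\delta^2\log\frac1\delta))$. Apply this with $\delta=300\veps$ to the Gram matrix of the vectors $v_i/\|v_i\|$, whose rank is at most $k$.
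\end{proof}

{\small
\begin{thebibliography}{GKL03}\compactify
\bibitem[Alo03]{Alon03} N. Alon. Problems and results in extremal combinatorics I. \emph{Discrete Math.} 273, 2003.
\bibitem[AK17]{AK17} N. Alon and B. Klartag. Optimal compression of approximate inner products and dimension reduction. \emph{FOCS} 2017. arXiv:1610.00239.
\bibitem[Ass83]{Ass83} P. Assouad. Plongements lipschitziens dans $\R^n$. \emph{Bull. Soc. Math. France} 111, 1983.
\bibitem[BRS11]{BRS11} Y. Bartal, B. Recht and L. J. Schulman. Dimensionality reduction: beyond the Johnson--Lindenstrauss bound. \emph{SODA} 2011.
\bibitem[DRS12]{DRS12} B. Durand, A. Romashchenko and A. Shen. Fixed-point tile sets and their applications. \emph{J. Comput. System Sci.} 78, 2012.
\bibitem[G\'ac01]{Gac01} P. G\'acs. Reliable cellular automata with self-organization. \emph{J. Stat. Phys.} 103, 2001.
\bibitem[GK15]{GK15} L.-A. Gottlieb and R. Krauthgamer. A nonlinear approach to dimension reduction. \emph{Discrete Comput. Geom.} 54, 2015. arXiv:0907.5477.
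\bibitem[GKL03]{GKL03} A. Gupta, R. Krauthgamer and J. R. Lee. Bounded geometries, fractals, and low-distortion embeddings. \emph{FOCS} 2003.
\bibitem[JL84]{JL84} W. B. Johnson and J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. \emph{Contemp. Math.} 26, 1984.
\bibitem[Kah81]{Kah81} J.-P. Kahane. H\'elices et quasi-h\'elices. In \emph{Mathematical Analysis and Applications, Part B}, 1981.
\bibitem[LP01]{LP01} U. Lang and C. Plaut. Bilipschitz embeddings of metric spaces into space forms. \emph{Geom. Dedicata} 87, 2001.
\bibitem[LN17]{LN17} K. G. Larsen and J. Nelson. Optimality of the Johnson--Lindenstrauss lemma. \emph{FOCS} 2017.
\bibitem[MT10]{MT10} R. A. Moser and G. Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J. ACM} 57, 2010.
\bibitem[NN12]{NN12} A. Naor and O. Neiman. Assouad's theorem with dimension independent of the snowflaking. \emph{Rev. Mat. Iberoam.} 28, 2012.
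\bibitem[NR26]{NR26} A. Naor and K. Ren. A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction. arXiv:2609.01079.
\bibitem[Nas54]{Nas54} J. Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.} 60, 1954.
\bibitem[Ope26]{Ope26} OpenAI. A doubling Hilbert subset with no finite-dimensional bi-Lipschitz embedding. Preprint, github.com/openai/math, September 2026.
\bibitem[Ryo26]{Ryo26} S.-Y. Ryoo. Improved Assouad embeddings for doubling subsets of Hilbert space. arXiv:2612.44237.
\bibitem[Sch37]{Sch37} I. J. Schoenberg. On certain metric spaces arising from Euclidean spaces by a change of metric and their imbedding in Hilbert space. \emph{Ann. of Math.} 38, 1937.
\bibitem[Sch38]{Sch38} I. J. Schoenberg. Metric spaces and positive definite functions. \emph{Trans. Amer. Math. Soc.} 44, 1938.
\bibitem[Tal92]{Tal92} M. Talagrand. Approximating a helix in finitely many dimensions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 28, 1992.
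\end{thebibliography}
}

\appendix
\section{Omitted proofs}\label{sec:A}

\begin{proof}[Proof of Lemma \ref{lem:decay}]
Let $p=(a,b)$ and $q=(x,y)$. Write $r=|p|$, $s=|q|$ and $\ell=\diam(p\cup q)$, and assume $r\ge s$, so that $\Delta(p,q)=\ell/s$. By polarization,
\[
 2(rs)^\alpha\ip{u_p}{u_q}=\big(\|a-y\|^{2\alpha}-\|a-x\|^{2\alpha}\big)+\big(\|b-x\|^{2\alpha}-\|b-y\|^{2\alpha}\big).
\]
Suppose first that $\ell\le4r$. Each bracket has absolute value at most $s^{2\alpha}$ if $\alpha\le1/2$, and at most $2s\ell^{2\alpha-1}$ if $\alpha\ge1/2$. In both cases $|\ip{u_p}{u_q}|\le8(s/\ell)^{\ta}$.

If $\ell>4r$, then the segments $[a,b]$ and $[x,y]$ are at distance at least $\ell/2$. The right-hand side is a mixed second difference of $z\mapsto\|z\|^{2\alpha}$, whose Hessian has norm at most $2\|z\|^{2\alpha-2}$. Hence $|\ip{u_p}{u_q}|\le(rs)^{1-\alpha}(\ell/2)^{2\alpha-2}\le4(s/\ell)^{1-\alpha}$.
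\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tests}]
Let $b=2^{1/\ta}\ge4$. For $i\in\mathbb Z$ choose $b^i$-nets $N_i$ with $N_{i+1}\subseteq N_i$. Call a pair $e$ a test if, for some $i$, both of its points lie in $N_i$ and $|e|\le b^{i+3}$.

(a) If $\rho(e,f)\le R$, then $\Delta(e,f)\le b^{R-1}$. So the points of $f$ are within $b^{R-1}|e|$ of the first point of $e$, and $|f|\ge b^{1-R}|e|$. Hence they lie in $N_i$, where $i$ is the least integer with $b^i\ge b^{-R-2}|e|$. There are at most $(4b^{2R+1})^d\le b^{4Rd}$ such points, and so at most $b^{8Rd}=2^{DR}$ such tests.

(b) Let $p=(x,y)$, and choose $i$ with $b^{i+1}\le|p|<b^{i+2}$. Let $x_j,y_j$ be the points of $N_j$ nearest to $x,y$. For all sufficiently negative $j$ they equal $x,y$. Thus $\Psi(x)-\Psi(y)$ is the sum of the increments of $\Psi$ over the pair $(x_i,y_i)$ and over the pairs $(x_{j-1},x_j)$ and $(y_j,y_{j-1})$ with $j\le i$, where we omit those whose two points coincide. All these pairs $e$ are tests, and each contributes $(|e|/|p|)^\alpha$ to the coefficient of $u_e$.

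For $e=(x_i,y_i)$ we have $|p|/2\le|e|\le3|p|/2$ and $\rho(p,e)=O(1)$. For a pair $e$ of index $j$ we have $|e|\le2b^j$ and $\Delta(p,e)\le2|p|/|e|$. Since $b^\alpha\ge2$,
\[
 (|e|/|p|)^\alpha\,2^{\rho(p,e)/2}\le2(|e|/|p|)^{\alpha/2}\le2\cdot2^{-(i-j)/2}.
\]
Summing over $j\le i$ completes the proof.
\end{proof}

\end{document}
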